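\documentclass[12pt]{amsart}
\usepackage{amsmath,amssymb}
\usepackage{enumerate}
\usepackage{mathrsfs}
\usepackage{bbm}

\newtheorem{thm}{Theorem}[section]
\newtheorem{cor}[thm]{Corollary}
\newtheorem{lem}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\theoremstyle{definition}
\newtheorem{defin}[thm]{Definition}
\theoremstyle{remark}
\newtheorem*{remark}{Remark}
\numberwithin{equation}{section}

\newcommand{\lin}{\operatorname{span}}
\newcommand{\dist}{\operatorname{dist}}
\newcommand{\Id}{\operatorname{Id}}
\newcommand{\dif}{\,\mathrm{d}}
\newcommand{\charfun}{\mathbbm 1}
\newcommand{\R}{\mathbb R}
\newcommand{\C}{\mathbb C}

\begin{document}
\title[Isomorphic classification of the spaces $C^k$]{Isomorphic classification of spaces of continuously differentiable functions}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We show that for $n\geq 2$, the Banach spaces $C^k([0,1]^n)$, $k=0,1,2,\ldots$, are pairwise non-isomorphic. More precisely, the number of partial derivatives of highest order is monotone under complemented embeddings. An analysis of the case of equality completes the isomorphic classification of the spaces $C^k([0,1]^n)$ for all $k$ and $n$.
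\end{abstract}

\maketitle

\section{Introduction}
In this article we decide when two of the Banach spaces $C^k(I^n)$ are isomorphic. Here $I=[0,1]$, and $C^k(I^n)$ consists of the functions on the cube $I^n$ whose partial derivatives up to order $k$ are continuous. We first recall what is known for one variable, and then for several variables. As a general reference we use the survey \cite{PW}.

For $n=1$, differentiation shows that all spaces $C^k(I)$ are isomorphic to $C(I)$. By Milutin's theorem \cite{Milutin}, the same is true of $C(I^n)$ for every $n$. Thus, as long as $n=1$ or $k=0$, the Banach space remembers neither the smoothness nor the dimension.

Now let $n\geq2$ and $k\geq1$. The following statements are known.
\begin{enumerate}
\item $C^k(I^n)$ is not isomorphic to a complemented subspace of a space $C(K)$. This was stated by Grothendieck \cite{Grothendieck} and proved by Henkin \cite{Henkin}.
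\item $C^k(I^n)$ is not even isomorphic to a quotient of a space $C(K)$ (Kislyakov \cite{Kislyakov}, see also \cite{KwapienPelczynski}). Results of this type extend to anisotropic smoothness \cite{PelczynskiSenator,KMS}.
\item If $M$ is a compact smooth manifold of dimension $n$, then $C^k(M)$ is isomorphic to $C^k(I^n)$ \cite{Mityagin}, and it has a basis built from splines \cite{CiesielskiFigiel}.
\end{enumerate}
Items (1) and (2) separate all these spaces from $C(K)$ in the same way. They leave open the old question whether the isomorphic type depends on the order of smoothness. To our knowledge, this was not known even for the pair $C^1(I^2)$, $C^2(I^2)$.

We answer this question. Denote by
\[
 d(n,k)=\binom{n+k-1}{k}
\]
the number of partial derivatives of order exactly $k$ in $n$ variables. Our main result (Theorem~\ref{thm:main}) states that for $n\geq2$ and $k\geq1$, the space $C^k(I^n)$ can be isomorphic to a complemented subspace of $C^l(I^m)$ only if
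\begin{equation}\label{eq:intro}
 (n,k)=(m,l)\qquad\text{or}\qquad d(n,k)<d(m,l).
\end{equation}
In particular, $C^k(I^n)$ is not isomorphic to a complemented subspace of $C^l(I^n)$ if $l<k$. Applying \eqref{eq:intro} in both directions, we see that the isomorphisms in the second paragraph are the only ones among the spaces $C^k(I^n)$.

The idea of the proof is as follows. Operators between spaces of $k$th gradients are given by kernels whose values are matrix measures. If an operator maps $k$th gradients to $k$th gradients, then the atom of its kernel on the diagonal is a multiple of the identity matrix. Given a factorization of the identity of $C^k(I^n)$ through $C^l(I^m)$, we may insert an arbitrary cutoff function between the two factors, because this only causes a compact error. Varying the cutoff, we find that the identity \emph{matrix} of size $d(n,k)$ factors through $\C^{d(m,l)}$. This already settles the case $m=n$. Coincidences such as $d(2,2)=d(3,1)$ require a second argument, which rests on the structure theorem of De Philippis and Rindler \cite{DPR} for singular measures.

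Several ingredients have a history. Isolating the atomic part of a representing kernel is the method of Kalton \cite{Kalton} for operators on $L^p$, $p\leq1$, and we detect atoms by averaging Fourier transforms as in Wiener's lemma. The compactness of the error caused by a cutoff was exploited for $C^k$ by Bourgain \cite{Bourgain}. For uniform algebras it is a form of tightness \cite{ColeGamelin,Saccone}. The Fourier arguments in Section~\ref{sec:proof} are in the spirit of compensated compactness \cite{Tartar,JMR}.

Section~\ref{sec:prelim} contains notation and the facts about gradients and kernels that we need. In Section~\ref{sec:atoms} we obtain the factorization of the identity matrix. The main result and its consequences are stated in Section~\ref{sec:main}, and its proof is completed in Section~\ref{sec:proof}.

\section{Preliminaries}\label{sec:prelim}
All function spaces are complex. The results for real spaces follow by complexification. Finite-dimensional spaces carry the Euclidean norm, and $|E|$ is the Lebesgue measure of a set $E$. We write $\widehat g$ for the unitary Fourier transform. A matrix is called \emph{scalar} if it is a multiple of the identity.

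\subsection{Monomials}
Let $V_{n,k}=\C^{d(n,k)}$, with coordinates and unit vectors $e_\alpha$ indexed by the multiindices $\alpha$ of length $|\alpha|=k$. For $\zeta\in\R^n$ put
\[
 [\zeta]_k=(\zeta^\alpha)_{|\alpha|=k}\in V_{n,k},
\]
so that $|[\zeta]_k|\leq|\zeta|^k$. Linear functionals on $V_{n,k}$, evaluated at $[\zeta]_k$, are exactly the homogeneous polynomials of degree $k$ in $\zeta$.

\begin{lem}\label{lem:alg}
Let $k\geq1$.
\begin{enumerate}[(a)]
\item If $[\zeta]_k$ is an eigenvector of a matrix $A$ for every $\zeta\neq0$, then $A$ is scalar.
\item If $r\leq k+1$ and the non-zero vectors $\zeta_1,\ldots,\zeta_r$ are pairwise non-parallel, then $[\zeta_1]_k,\ldots,[\zeta_r]_k$ are linearly independent.
\item If $\Pi\subset\R^n$ is a two-dimensional subspace, then $\lin\{[\zeta]_k:\zeta\in\Pi\}$ has dimension $k+1$.
\end{enumerate}
\end{lem}
\begin{proof}
(a) On an open ball not containing $0$, the eigenvalue depends continuously on $\zeta$ and takes finitely many values, so it is constant. The vectors $[\zeta]_k$ with $\zeta$ in this ball span $V_{n,k}$, since a non-zero polynomial cannot vanish on a ball.

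(b) Given $i$, a suitable product of $k$ linear forms vanishes at all $\zeta_j$ with $j\neq i$, but not at $\zeta_i$.

(c) The vector $[sa+tb]_k$ is a homogeneous polynomial of degree $k$ in $(s,t)$. Hence the dimension is at most $k+1$, and (b) gives equality.
\end{proof}

\subsection{Spaces of gradients}
For $u\in C^k(I^n)$, write $D^ku=(\partial^\alpha u)_{|\alpha|=k}$ and define
\[
 G_{n,k}=\{D^ku:u\in C^k(I^n)\}\subset C(I^n;V_{n,k}),
\]
equipped with the supremum norm. For $F\in G_{n,k}$, let $JF$ be the unique function with $D^kJF=F$ whose derivatives of order less than $k$ vanish at $0$. By Taylor's formula, $J:G_{n,k}\to C^k(I^n)$ is bounded. Thus $G_{n,k}$ is closed, and $JD^k$ differs from the identity of $C^k(I^n)$ by an operator of finite rank.

If $\chi$ is smooth, then $\chi D^ku-D^k(\chi u)$ only involves derivatives of $u$ of order less than $k$. By the Arzel\`a--Ascoli theorem, the operator
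\begin{equation}\label{eq:leibniz}
 G_{n,k}\to C(I^n;V_{n,k}),\qquad F\mapsto \chi F-D^k(\chi JF),
\end{equation}
is therefore compact.

\begin{lem}\label{lem:fourier}
Let $\theta\in C_c^\infty((0,1)^n)$. Then, uniformly for $F$ in bounded subsets of $G_{n,k}$,
\[
 \dist\Big(\int\theta(x)F(x)e^{-i\omega\cdot x}\dif x,\ \C[\omega]_k\Big)\to0\qquad\text{as }|\omega|\to\infty.
\]
\end{lem}
\begin{proof}
The Fourier transform of $D^k(\theta JF)$ at $\omega$ is a multiple of $[\omega]_k$. By \eqref{eq:leibniz}, the functions $\theta F-D^k(\theta JF)$ lie in a compact subset of $L^1$. On such a set, the Riemann--Lebesgue lemma holds uniformly.
\end{proof}

The following definition is the vector-valued form of the one in \cite{Saccone}.

\begin{defin}\label{def:tight}
Let $K$ be a compact metric space and $W$ a finite-dimensional space. A closed subspace $Y\subset C(K;W)$ is \emph{strongly tight} if, for every $\chi\in C(K)$, the operator
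\[
 Y\to C(K;W)/Y,\qquad g\mapsto\chi g+Y,
\]
is compact.
\end{defin}

It suffices to check this for a dense set of functions $\chi$. Hence \eqref{eq:leibniz} shows that $G_{m,l}\subset C(I^m;V_{m,l})$ is strongly tight for all $m\geq1$ and $l\geq0$.

Every compact subset of a quotient of a Banach space is the image of a compact set. So if $Y$ is strongly tight, $\chi\in C(K)$ and $\mathscr B\subset Y$ is bounded, there is a compact set $\mathscr C\subset C(K;W)$ with
\begin{equation}\label{eq:tight}
 \chi\mathscr B\subset Y+\mathscr C.
\end{equation}

\subsection{Kernels}
Let $Z$ and $K$ be compact metric spaces. A \emph{kernel} is a family $(\kappa_z)_{z\in Z}$ of matrix-valued Borel measures on $K$ of uniformly bounded variation, so that $z\mapsto\kappa_z(A)$ is Borel for all Borel sets $A\subset K$. It defines the operator
\[
 (\kappa g)(z)=\int_K\kappa_z(\mathrm dy)\,g(y),
\]
which is bounded between the spaces of bounded vector-valued Borel functions with the supremum norm. We denote by $|\kappa_z|$ the sum of the variations of the entries of $\kappa_z$. This is again a kernel. The function $(z,y)\mapsto\kappa_z(\{y\})$ is Borel, being the pointwise limit of the integrals of $\max(0,1-j\dist(y,\cdot))$ against $\kappa_z$ as $j\to\infty$.

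\begin{lem}\label{lem:kernel}
Let $V,W$ be finite-dimensional, let $Y\subset C(K;W)$ be a closed subspace and let $T:Y\to C(Z;V)$ be bounded. Then there is a kernel $\kappa$ with $Tg=\kappa g$ for all $g\in Y$.
\end{lem}
\begin{proof}
We may assume $V=\C$ and $\|T\|\leq1$. By the Hahn--Banach theorem, restriction maps the closed unit ball of $C(K;W)^*$ onto that of $Y^*$. In the weak$^*$ topologies, this is a continuous surjection between compact metrizable spaces. By the Kuratowski--Ryll-Nardzewski theorem \cite[Theorem 12.13]{Kechris}, it has a Borel right inverse $\Phi$. Let $\kappa_z$ be the image under $\Phi$ of the functional $g\mapsto Tg(z)$. Then $\kappa g$ is Borel for all continuous $g$, and by a monotone class argument for all bounded Borel $g$.
\end{proof}

\subsection{Measures that annihilate gradients}
We use the following result of De Philippis and Rindler \cite[Theorem 1.1]{DPR}.

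\begin{thm}\label{thm:dpr}
Let $A_\beta$, $|\beta|=l$, be constant real matrices, and let $\mu$ be an $\R^N$-valued Radon measure on $\R^m$ with $\sum_\beta A_\beta\partial^\beta\mu=0$ in the sense of distributions. Then, for almost every $y$ with respect to the singular part of $|\mu|$, there is a unit vector $\xi\in\R^m$ so that
\[
 \sum_{|\beta|=l}\xi^\beta A_\beta\frac{\mathrm d\mu}{\mathrm d|\mu|}(y)=0.
\]
\end{thm}

As in \cite{DPR}, we apply it to several measures at once. For $a,b\in V_{m,l}$, write $a\cdot b=\sum_\beta a_\beta b_\beta$.

\begin{cor}\label{cor:dpr}
Let $l\geq1$, let $\tau$ be a finite positive measure on $I^m$ with singular part $\tau^s$, and let $s_1,s_2,\ldots\in L^1(\tau;V_{m,l})$ satisfy
\[
 \int s_j\cdot g\dif\tau=0,\qquad g\in G_{m,l},\ j\geq1.
\]
Then for $\tau^s$-a.e.\ $y$ there is a unit vector $\xi\in\R^m$ with $s_j(y)\cdot[\xi]_l=0$ for all $j$.
\end{cor}
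\begin{proof}
Extend $\tau$ by zero to $\R^m$. Taking $g=D^lv$ with $v\in C_c^\infty(\R^m)$, we get $\sum_\beta\partial^\beta(s_{j,\beta}\tau)=0$ on $\R^m$. Apply Theorem~\ref{thm:dpr} to the vector measure consisting of the real and imaginary parts of $s_1\tau,\ldots,s_r\tau$. For $\tau^s$-a.e.\ $y$, this gives a unit vector $\xi$ that works for all $j\leq r$. (At points where $s_1,\ldots,s_r$ all vanish, any $\xi$ works.) The compactness of the sphere allows us to let $r\to\infty$.
\end{proof}

In several variables, there are enough smooth annihilating fields.

\begin{lem}\label{lem:sigma}
Let $n\geq2$ and $|\alpha|=k\geq1$. There is a smooth field $\sigma_\alpha:\R^n\to V_{n,k}$, supported in the unit ball, with $\sigma_\alpha(0)=e_\alpha$ and
\[
 \int\sigma_\alpha\Big(\frac{x-z}{r}\Big)\cdot F(x)\dif x=0,\qquad F\in G_{n,k},
\]
whenever the closed ball with center $z$ and radius $r$ lies in $(0,1)^n$.
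\end{lem}
\begin{proof}
Choose $i\neq j$ and multiindices $\gamma,\beta$ with $\partial^\alpha=\partial_i\partial^\gamma$ and $\partial^\beta=\partial_j\partial^\gamma$. Let $\varphi$ be smooth, supported in the unit ball and equal to $x_j$ near $0$. Set $\sigma_\alpha=(\partial_j\varphi)e_\alpha-(\partial_i\varphi)e_\beta$. The assertion follows by rescaling from the identity $\int(\partial_j\varphi\,\partial_ih-\partial_i\varphi\,\partial_jh)=0$, valid for $h\in C^1$, which we apply to $h=\partial^\gamma JF$.
\end{proof}

\section{Diagonal atoms}\label{sec:atoms}
In this section we fix $n,k\geq1$ and abbreviate $X=G_{n,k}$, $V=V_{n,k}$ and $[\zeta]=[\zeta]_k$.

\subsection{Kernels that preserve gradients}
\begin{prop}\label{prop:scalar}
Let $(\kappa_x)_{x\in I^n}$ be a kernel on $I^n$ whose values are matrices acting on $V$. Assume that there is a compact set $\mathscr C$ of bounded Borel functions, in the supremum norm, with the following property: for every $F\in X$ with $\|F\|\leq1$, there is $H\in X$ with $\kappa F-H\in\mathscr C$. Then, for every $\theta\in C_c^\infty((0,1)^n)$, the matrix
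\[
 A_\theta=\int\theta(x)\kappa_x(\{x\})\dif x
\]
is scalar. If we can always take $H=F$, then $A_\theta=\big(\int\theta\big)\Id$.
\end{prop}
\begin{proof}
Let $\mu$ be the image of the matrix measure $\theta(x)\kappa_x(\mathrm dx')\dif x$ under the map $(x,x')\mapsto x'-x$. Then $\mu(\{0\})=A_\theta$. Put $M(\omega)=\int e^{i\omega\cdot z}\mu(\mathrm dz)$. By the Riemann--Lebesgue lemma and dominated convergence, every $\rho\in C_c(\R^n)$ satisfies
\begin{equation}\label{eq:wiener}
 \int\rho(\zeta)M(R\zeta)\dif\zeta=\int\Big(\int\rho(\zeta)e^{iR\zeta\cdot z}\dif\zeta\Big)\mu(\mathrm dz)\to A_\theta\int\rho
\end{equation}
as $R\to\infty$.

Let $\Omega=\{\zeta\in\R^n:1/2<|\zeta|<1\}$. For $\zeta\in\Omega$ and $R>0$, the field
\[
 F_{R,\zeta}(x)=[\zeta]e^{iR\zeta\cdot x}=D^k\big((iR)^{-k}e^{iR\zeta\cdot x}\big)
\]
belongs to the unit ball of $X$. Let $H_{R,\zeta}\in X$ correspond to it by assumption. The fields $H_{R,\zeta}$ are uniformly bounded, since $\kappa$ and $\mathscr C$ are bounded. Moreover,
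\begin{equation}\label{eq:symbol}
\begin{aligned}
 M(R\zeta)[\zeta]&=\int\theta(x)(\kappa F_{R,\zeta})(x)e^{-iR\zeta\cdot x}\dif x\\
 &=\int\theta(x)H_{R,\zeta}(x)e^{-iR\zeta\cdot x}\dif x+o(1)
\end{aligned}
\end{equation}
as $R\to\infty$, uniformly in $\zeta\in\Omega$, because $\mathscr C$ is compact.

Fix multiindices $\alpha,\beta$ of length $k$ and consider the functional $b_\zeta(v)=\zeta^\beta v_\alpha-\zeta^\alpha v_\beta$ on $V$, which vanishes at $[\zeta]$. By \eqref{eq:symbol} and Lemma~\ref{lem:fourier}, we have $b_\zeta(M(R\zeta)[\zeta])\to0$ uniformly on $\Omega$. We multiply this by $\rho\in C_c(\Omega)$ and integrate. Applying \eqref{eq:wiener} to the products of $\rho$ with monomials, we obtain
\[
 \int\rho(\zeta)\,b_\zeta\big(A_\theta[\zeta]\big)\dif\zeta=0.
\]
Thus the polynomial $b_\zeta(A_\theta[\zeta])$ vanishes identically. As this holds for all $\alpha$ and $\beta$, the vector $A_\theta[\zeta]$ is a multiple of $[\zeta]$ for every $\zeta\neq0$. By Lemma~\ref{lem:alg}(a), $A_\theta$ is scalar.

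If $H_{R,\zeta}=F_{R,\zeta}$, then \eqref{eq:symbol} reads $M(R\zeta)[\zeta]=[\zeta]\int\theta+o(1)$. The same averaging yields $A_\theta[\zeta]=[\zeta]\int\theta$ for $\zeta\in\Omega$, which is the last assertion.
\end{proof}

\subsection{Factorization of the identity matrix}\label{sec:factor}
Let $Y\subset C(K;W)$ be strongly tight, and let $S:X\to Y$ and $T:Y\to X$ be bounded operators so that $TS-\Id$ is compact. By Lemma~\ref{lem:kernel}, there are kernels $P$ and $Q$ with
\[
 SF(y)=\int_{I^n}P_y(\mathrm dx)F(x),\qquad Tg(x)=\int_KQ_x(\mathrm dy)g(y)
\]
for $F\in X$ and $g\in Y$. Consider the matrix measure $Q_x(\mathrm dy)\dif x$ on $I^n\times K$. Let $\pi$ be its variation and $q$ a bounded Borel density, so that
\begin{equation}\label{eq:q}
 Q_x(\mathrm dy)\dif x=q(x,y)\,\pi(\mathrm dx,\mathrm dy).
\end{equation}
The marginal of $\pi$ on $I^n$ is absolutely continuous. Finally, put
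\[
 p(x,y)=P_y(\{x\}).
\]
Thus $p(x,y):V\to W$ and $q(x,y):W\to V$ are linear maps.

\begin{prop}\label{prop:factor}
The set $\Gamma$ of all $(x,y)\in(0,1)^n\times K$ for which $q(x,y)p(x,y)$ is a non-zero scalar matrix satisfies $\pi(\Gamma)>0$. In particular, $\dim W\geq d(n,k)$.
\end{prop}
\begin{proof}
For $\chi\in C(K)$, define the kernel
\[
 \kappa_x^\chi(A)=\int_K\chi(y)\,Q_x(\mathrm dy)\,P_y(A),\qquad A\subset I^n\text{ Borel}.
\]
Then $\kappa^\chi F=Q(\chi SF)$ for $F\in X$. If $\|F\|\leq1$, we use \eqref{eq:tight} to write $\chi SF=g+h$, where $g\in Y$ and $h$ lies in a compact set $\mathscr C$ that does not depend on $F$. Consequently,
\[
 \kappa^\chi F=Tg+Qh,\qquad Tg\in X,
\]
and $Qh$ lies in the compact set $Q\mathscr C$. So Proposition~\ref{prop:scalar} applies to $\kappa^\chi$. By \eqref{eq:q}, it shows that
\begin{equation}\label{eq:thetachi}
 \int\theta(x)\kappa^\chi_x(\{x\})\dif x=\int\theta(x)\chi(y)\,q(x,y)p(x,y)\dif\pi(x,y)
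\end{equation}
is scalar for all $\theta\in C_c^\infty((0,1)^n)$ and $\chi\in C(K)$. The products $\theta(x)\chi(y)$ determine measures on $(0,1)^n\times K$. Hence the off-diagonal entries of $qp$, and the differences of its diagonal entries, vanish $\pi$-a.e.\ on this set. That is, $qp$ is scalar there $\pi$-a.e.

For $\chi=1$, we have $\kappa^\chi F=TSF=F+(TS-\Id)F$. By the last assertion of Proposition~\ref{prop:scalar}, the matrix \eqref{eq:thetachi} then equals $(\int\theta)\Id$. Therefore $qp$ does not vanish $\pi$-a.e.\ on $(0,1)^n\times K$, which gives $\pi(\Gamma)>0$. At any point of $\Gamma$, the map $p(x,y):V\to W$ is injective.
\end{proof}

\section{Complemented embeddings of spaces of smooth functions}\label{sec:main}
Observe that $d(n,k)=1$ exactly if $n=1$ or $k=0$. The number $d(n,k)$ is strictly increasing in $k$ if $n\geq2$, and strictly increasing in $n$ if $k\geq1$.

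\begin{thm}\label{thm:main}
Let $n\geq2$, $k\geq1$, $m\geq1$ and $l\geq0$. Assume that $C^k(I^n)$ is isomorphic to a complemented subspace of $C^l(I^m)$. Then either $(n,k)=(m,l)$ or $d(n,k)<d(m,l)$.
\end{thm}

\begin{cor}\label{cor:class}
The spaces $C^k(I^n)$ and $C^l(I^m)$ are isomorphic if and only if $(n,k)=(m,l)$ or $d(n,k)=d(m,l)=1$. In particular, for every $n\geq2$, the spaces $C^k(I^n)$, $k\geq0$, are pairwise non-isomorphic.
\end{cor}
\begin{proof}
If $d(n,k)=d(m,l)=1$, both spaces are isomorphic to $C(I)$, as recalled in the introduction. Conversely, assume that the spaces are isomorphic. We may suppose that $d(n,k)\geq d(m,l)$. If $d(n,k)\geq2$, Theorem~\ref{thm:main} gives $(n,k)=(m,l)$.
\end{proof}

Proposition~\ref{prop:factor} also applies to spaces that have nothing to do with derivatives.

\begin{cor}\label{cor:tight}
Let $n\geq2$ and $k\geq1$, and let $K$ be a compact metric space. Then $C^k(I^n)$ is not isomorphic to a complemented subspace of any strongly tight subspace of $C(K)$.
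\end{cor}
\begin{proof}
Otherwise the identity of $G_{n,k}$ would factor through this subspace. Proposition~\ref{prop:factor} with $W=\C$ would give $d(n,k)\leq1$.
\end{proof}

For the subspace $C(K)$ itself, this is the theorem of Grothendieck and Henkin. The disc algebra and the ball algebras are strongly tight as well \cite{Saccone}.

\begin{remark}
We add three comments on the scope of Theorem~\ref{thm:main}.
\begin{enumerate}
\item The theorem and both corollaries remain true if the cubes are replaced by closed smooth manifolds of the same dimensions. This follows from item (3) of the introduction.
\item The second alternative does occur. If $n<m$ and $k\leq l$, then $C^k(I^n)$ is isomorphic to a complemented subspace of $C^l(I^m)$. Indeed, the operator that restricts $\partial_m^{\,l-k}v$ to $I^n\times\{0\}$ maps $C^l(I^m)$ to $C^k(I^n)$. It has a bounded linear right inverse by Whitney's extension theorem \cite[Chapter VI]{Stein}.
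\item We do not decide whether the pairs in (2) are the only ones for which the second alternative occurs. The proof uses the supremum norm through Lemma~\ref{lem:kernel}, and we make no claim about the Sobolev spaces $W^{k,1}$.
\end{enumerate}
\end{remark}

\section{Proof of Theorem~\ref{thm:main}}\label{sec:proof}
Let $S_0:C^k(I^n)\to C^l(I^m)$ and $T_0:C^l(I^m)\to C^k(I^n)$ be bounded operators with $T_0S_0=\Id$. Put $X=G_{n,k}$ and $Y=G_{m,l}$, and define
\[
 S=D^lS_0J:X\to Y,\qquad T=D^kT_0J:Y\to X.
\]
Since $JD^l-\Id$ has finite rank, so does $TS-\Id$. Thus we are in the situation of Section~\ref{sec:factor} with $K=I^m$ and $W=V_{m,l}$, and we keep the notation introduced there. Proposition~\ref{prop:factor} gives $d(n,k)\leq d(m,l)$.

From now on, we assume that
\begin{equation}\label{eq:equal}
 d(n,k)=d(m,l).
\end{equation}
In particular, $m\geq2$ and $l\geq1$. It suffices to prove $k=l$, since \eqref{eq:equal} then implies $n=m$. By \eqref{eq:equal}, both $p(x,y)$ and $q(x,y)$ are invertible for $(x,y)\in\Gamma$.

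\subsection{Passing to a graph}
Each measure $P_y$ has at most countably many atoms. Hence, for each $y$, there are at most countably many $x$ with $(x,y)\in\Gamma$. By the Lusin--Novikov theorem \cite[Theorem 18.10]{Kechris}, the Borel set $\Gamma$ is a countable union of Borel graphs over subsets of $I^m$. So there are a Borel set $B\subset I^m$ and a Borel map $\delta:B\to(0,1)^n$ whose graph
\[
 \Gamma_0=\{(\delta(y),y):y\in B\}\subset\Gamma
\]
satisfies $\pi(\Gamma_0)>0$. Let $\lambda$ be the marginal on $I^m$ of the restriction of $\pi$ to $\Gamma_0$. Then $\lambda\neq0$. The image of $\lambda$ under $\delta$ is absolutely continuous, because it is dominated by the marginal of $\pi$ on $I^n$.

Let $\tau$ be the marginal of $\pi$ on $I^m$, and disintegrate $\pi=\pi_y(\mathrm dx)\tau(\mathrm dy)$ with probability measures $\pi_y$. Then
\begin{equation}\label{eq:lambda}
 \lambda(\mathrm dy)=\charfun_B(y)\,\pi_y(\{\delta(y)\})\,\tau(\mathrm dy).
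\end{equation}

\begin{lem}\label{lem:ac}
The measure $\lambda$ is absolutely continuous.
\end{lem}
\begin{proof}
Let $\Sigma$ be the countable family of the fields $\sigma_\alpha((\cdot-z)/r)$ from Lemma~\ref{lem:sigma} with rational $z$ and $r$. For $\sigma\in\Sigma$, define $s_\sigma(y)\in W$ by
\[
 s_\sigma(y)\cdot w=\int\sigma(x)\cdot q(x,y)w\ \pi_y(\mathrm dx),\qquad w\in W.
\]
For $g\in Y$, we have $Tg\in X$. Thus \eqref{eq:q} and Lemma~\ref{lem:sigma} give
\[
 \int s_\sigma\cdot g\dif\tau=\int\sigma(x)\cdot Tg(x)\dif x=0.
\]
By Corollary~\ref{cor:dpr}, for $\tau^s$-a.e.\ $y$ there is a unit vector $\xi$ so that
\begin{equation}\label{eq:annih}
 \int\sigma(x)\cdot q(x,y)[\xi]_l\ \pi_y(\mathrm dx)=0,\qquad\sigma\in\Sigma.
\end{equation}

Let $y\in B$ be such a point. Choose rational $z_j\to\delta(y)$ and $r_j\to0$ with $|z_j-\delta(y)|/r_j\to0$. For large $j$, the fields $\sigma_\alpha((\cdot-z_j)/r_j)$ belong to $\Sigma$. They are uniformly bounded and converge pointwise to $e_\alpha\charfun_{\{\delta(y)\}}$. Passing to the limit in \eqref{eq:annih} for each $\alpha$, we obtain
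\[
 \pi_y(\{\delta(y)\})\,q(\delta(y),y)[\xi]_l=0.
\]
The matrix $q(\delta(y),y)$ is invertible and $[\xi]_l\neq0$. Hence $\pi_y(\{\delta(y)\})=0$ for $\tau^s$-a.e.\ $y\in B$, and the assertion follows from \eqref{eq:lambda}.
\end{proof}

We now replace $B$ by the subset on which the density of $\lambda$ is positive. Then $|B|>0$, and for every $h\in L^1(B)$, the image of $h(y)\dif y$ under $\delta$ is absolutely continuous on $\R^n$. By the Riemann--Lebesgue lemma, for every $\eta\in\R^n\setminus\{0\}$,
\begin{equation}\label{eq:weak}
 e^{it\eta\cdot\delta}\to0\qquad\text{weak$^*$ in $L^\infty(B)$ as }t\to\infty.
\end{equation}

Almost every value of the function $y\mapsto p(\delta(y),y)$ on $B$ belongs to its essential range. We can therefore fix an \emph{invertible} linear map $L:V_{n,k}\to V_{m,l}$ so that the set
\[
 B_\varepsilon=\{y\in B:\|p(\delta(y),y)-L\|\leq\varepsilon\}
\]
has positive measure for every $\varepsilon>0$.

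\subsection{Directions of oscillation}
The next lemma says that the vector $L[\eta]_k$ restricts the directions in which $e^{it\eta\cdot\delta}$ can oscillate.

\begin{lem}\label{lem:osc}
For every $\varepsilon>0$ there is a Borel set $E\subset B$ with $|E|>0$ so that for all $\eta\in\R^n\setminus\{0\}$, the functions $g_{t,\eta}=\charfun_Ee^{it\eta\cdot\delta}$ satisfy
\begin{equation}\label{eq:osc}
 \limsup_{t\to\infty}\int_{\R^m}|\widehat{g_{t,\eta}}(\xi)|^2\dist\big(L[\eta]_k,\C[\xi]_l\big)^2\dif\xi\leq C^2\varepsilon^2\,|[\eta]_k|^2\,|E|,
\end{equation}
where $C=2\|S\|+4$.
\end{lem}
\begin{proof}
For each $y\in B$, the quantity $|P_y|(\{x:0<|x-\delta(y)|<3r\})$ tends to $0$ as $r\to0$. Choose $r>0$ so that it is at most $\varepsilon$ on a subset of $B_\varepsilon$ of positive measure. Covering $I^n$ by finitely many balls of radius $r$, we find a point $x_0$ and a further subset $E$ of positive measure so that $|\delta(y)-x_0|<r$ for $y\in E$. Let $\psi$ be smooth with $0\leq\psi\leq1$, equal to $1$ for $|x-x_0|\leq r$ and equal to $0$ for $|x-x_0|\geq2r$.

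Fix $\eta\neq0$, abbreviate $N=|[\eta]_k|$, and consider
\[
 F_t=D^k\big((it)^{-k}\psi(x)e^{it\eta\cdot x}\big)\in X,\qquad H_t=SF_t\in Y.
\]
As $t\to\infty$, we have $F_t=\psi[\eta]_ke^{it\eta\cdot x}+o(1)$ uniformly. Therefore $\|H_t\|_\infty\leq\|S\|N+o(1)$. For $y\in E$, we split the integral $H_t(y)=\int P_y(\mathrm dx)F_t(x)$ into the contribution of the atom $\delta(y)$ and the rest. The choice of $E$ and $\psi$ gives
\begin{equation}\label{eq:Ht}
 \big|H_t(y)-L[\eta]_ke^{it\eta\cdot\delta(y)}\big|\leq2\varepsilon N+o(1),\qquad\text{uniformly for }y\in E.
\end{equation}

Take a sequence $t\to\infty$ along which the upper limit in \eqref{eq:osc} is attained. The functions $v_t=JH_t$ are bounded in $C^l(I^m)$. After passing to a subsequence, we may assume that $v_t\to v$ in $C^{l-1}(I^m)$ and $H_t\to H$ weak$^*$ in $L^\infty$. Then $D^lv=H$ in the sense of distributions on $(0,1)^m$, and $\|H\|_\infty\leq\|S\|N$. By \eqref{eq:weak} and \eqref{eq:Ht}, we also have $|H|\leq2\varepsilon N$ a.e.\ on $E$.

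Choose $\theta\in C_c^\infty((0,1)^m)$ with $\|\theta-\charfun_E\|_2\leq\varepsilon|E|^{1/2}$, and put $w_t=\theta(v_t-v)$. By the Leibniz rule, $D^lw_t=\theta(H_t-H)+o(1)$ in $L^2(\R^m)$. Hence
\begin{align*}
 \|D^lw_t-L[\eta]_k\,g_{t,\eta}\|_2
 &\leq\|(\theta-\charfun_E)(H_t-H)\|_2+\|\charfun_EH\|_2\\
 &\qquad+\|\charfun_EH_t-L[\eta]_k\,g_{t,\eta}\|_2+o(1)\\
 &\leq C\varepsilon N|E|^{1/2}+o(1).
\end{align*}
The Fourier transform of $D^lw_t$ at $\xi$ belongs to $\C[\xi]_l$. So \eqref{eq:osc} follows from Plancherel's theorem.
\end{proof}

\subsection{The inequality $l\leq k$}
The cone $\Lambda=\{c[\xi]_l:c\in\C,\ \xi\in\R^m\}$ is closed. Since $\|g_{t,\eta}\|_2^2=|E|$, inequality \eqref{eq:osc} implies
\[
 \dist(L[\eta]_k,\Lambda)\leq C\varepsilon|[\eta]_k|.
\]
The map $L$ does not depend on $\varepsilon$, so $L[\eta]_k\in\Lambda$. As $L$ is injective, for every $\eta\neq0$ there are $c(\eta)\neq0$ and $\xi(\eta)\in\R^m\setminus\{0\}$ with
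\begin{equation}\label{eq:cone}
 L[\eta]_k=c(\eta)[\xi(\eta)]_l.
\end{equation}
By Lemma~\ref{lem:alg}(b) and the injectivity of $L$, the vectors $\xi(\eta)$ and $\xi(\eta')$ are parallel exactly if $\eta$ and $\eta'$ are parallel.

Fix a two-dimensional subspace $\Pi\subset\R^n$. By Lemma~\ref{lem:alg}(c), the space
\[
 Z=\lin\{L[\eta]_k:\eta\in\Pi\}
\]
has dimension $k+1$. Choose $l+1$ pairwise non-parallel non-zero vectors $\eta\in\Pi$. By \eqref{eq:cone} and Lemma~\ref{lem:alg}(b), the corresponding vectors $L[\eta]_k\in Z$ are linearly independent. This proves $l\leq k$.

\subsection{The inequality $k\leq l$}
We claim that if $\eta_1,\eta_2,\eta_3\in\R^n$ are non-zero and $\eta_1+\eta_2+\eta_3=0$, then the vectors $\xi_j=\xi(\eta_j)$, $j=1,2,3$, are linearly dependent.

Assume that they are independent. Choose symmetric open cones $O_j\subset\R^m\setminus\{0\}$ with $\xi_j\in O_j$, so narrow that any three vectors, one from each cone, are linearly independent. Let $\phi_j$ be an even function, smooth away from $0$ and homogeneous of degree $0$, with $0\leq\phi_j\leq1$, that vanishes outside $O_j$ and equals $1$ near $\xi_j$. In the rest of this argument, the symbol $\lesssim$ indicates constants that do not depend on $\varepsilon$, $E$ and $t$.

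Let $\varepsilon>0$ and take $E$ from Lemma~\ref{lem:osc}. Put $g_j=g_{t,\eta_j}$ and define $h_j$ by $\widehat{h_j}=\phi_j\widehat{g_j}$. By \eqref{eq:cone}, Lemma~\ref{lem:alg}(b) and the compactness of the sphere, $\dist(L[\eta_j]_k,\C[\xi]_l)$ is bounded from below on the set where $\phi_j(\xi)\neq1$. Thus \eqref{eq:osc} gives, for sufficiently large $t$,
\[
 \|g_j-h_j\|_2\lesssim\varepsilon|E|^{1/2}.
\]
By the Mikhlin multiplier theorem \cite[Chapter IV]{Stein}, we have $\|h_j\|_4\lesssim\|g_j\|_4=|E|^{1/4}$. Replacing one factor at a time and using H\"older's inequality, we get
\begin{equation}\label{eq:tri}
 \Big|\int g_1g_2g_3-\int h_1h_2h_3\Big|\lesssim\varepsilon|E|.
\end{equation}
The first integral equals $|E|$, because $\eta_1+\eta_2+\eta_3=0$. The second integral is zero. Indeed, the Fourier transform of $h_1h_2\in L^2$ vanishes outside $O_1+O_2$, and this set does not meet $-O_3$. So \eqref{eq:tri} yields $1\lesssim\varepsilon$, which is false for small $\varepsilon$. This proves the claim.

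Let $a,b$ be a basis of $\Pi$, and let $\Pi'\subset\R^m$ be the two-dimensional space spanned by $\xi(a)$ and $\xi(b)$. For $s,s'\neq0$, the claim applied to $sa$, $s'b$ and $-(sa+s'b)$ shows that $\xi(sa+s'b)\in\Pi'$. Thus $\xi(\eta)\in\Pi'$ for all non-zero $\eta\in\Pi$. By \eqref{eq:cone},
\[
 Z\subset\lin\{[\xi]_l:\xi\in\Pi'\}.
\]
By Lemma~\ref{lem:alg}(c), the right-hand side has dimension $l+1$. Hence $k\leq l$.

We have shown that \eqref{eq:equal} implies $k=l$, and therefore $n=m$. Theorem~\ref{thm:main} is proved. \qed

\end{document}
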